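\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}

\title{The Top Characteristic Classes of Moduli Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf 1. Introduction.}
In [Liu], K. Liu used the heat kernel of a compact Lie group $G$ to evaluate intersection numbers on moduli spaces of flat $G$-bundles over a surface of genus $g$ with $s$ boundary components. He deduced that a Pontryagin class pairs to zero with the powers of the symplectic form once its degree exceeds $2g-2+s$ times the number of positive roots. Here we extend his formula so that the total Chern class appears in the integrand. We use it to find the exact degree at which the characteristic classes stop, and to compute the last of them.

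Let $G$ be simple and simply connected, with rank $\ell$ and Weyl group $W$, and let $g\geq1$. Let $M$ be the moduli space of irreducible flat connections with arbitrary prescribed boundary conjugacy classes, and put
$$D=\dim_{\mathbb C}M-(g-1)\ell .$$
Cohomology has real coefficients, and {\em degree} means half the usual degree. Let $A=\bigoplus A^m$ be the ring generated by the characteristic classes of the bundles attached to the boundary circles. It contains the Pontryagin ring of $M$, and an explicit product of roots $\eta\in A^D$. Let $E_g$ be the number of $g$-tuples in $W$ with no common non-zero fixed vector. We prove three statements (Theorem 3):

\smallskip
(A) $c_i(M)\cdot A^m=0$ whenever $m>\min(D,\,2D-2i)$.

(B) $A^D$ is spanned by $\eta$, and $\displaystyle c_D(M)=(-1)^\ell\,\frac{E_g}{E_1}\,\eta$.

(C) If there are no reducible connections, then $\eta\neq0$. So $D$ is exactly the top degree of $A$, and exactly the degree of the last non-zero Chern class.
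\smallskip

The cases $i=0$ and $m=0$ of (A) go back to conjectures of Newstead and Ramanan for $SU(2)$, proved by Thaddeus [Th] and Kirwan [Ki], and by Gieseker [Gi] and Zagier [Z]. For stable bundles of coprime rank $n$ and degree, Earl and Kirwan [EK] showed that $A$ stops exactly in degree $D=n(n-1)(g-1)$. Weaker bounds for parabolic bundles are in [GW]. For general $G$, the case $i=0$ can also be extracted from Witten's formulas [W], as proved in [Me].

On the basis of computer calculations, Earl and Kirwan made two conjectures [EK, \S5]: that $c_i=0$ for $i>D$, and that $c_D$ is a non-zero multiple of $\eta$. After work of Kiem and Li [KL] in rank three, Teleman and Woodward [TW], [TW1] proved the first for every $G$. To our knowledge the second has been known only in rank two, where (A)--(C) can be read from [EK, \S5]. We prove it in every rank. Up to an explicit sign, {\em the multiple is the number of subgroups of index $n$ in the free group on $g$ generators} (Corollary 1). The mixed range of (A) also appears to be new beyond rank two. We do not decide whether every $c_i$ with $i<D$ is non-zero; see Remark 4.

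Our starting point is the index formula of Teleman and Woodward, recalled in Sect.~2. In Sect.~3 we take a large level limit of it. The result is a sum over the solutions of Bethe equations, of the kind studied in [YY] and met on Higgs moduli spaces in [MNS]. In Sect.~4 we expand this sum at the two ends of the range of the Chern variable $t$. The expansion at $t=\infty$ is modelled on [TW1, \S4], where the analogous limit is shown to be finite; we need its value and the homogeneity of all its corrections. Sect.~5 treats regular generic holonomies, and Sect.~6 removes that restriction.

\vspace{.1in}

\S 2. A review of the index formula.

\S 3. Intersection numbers with the Chern class.

\S 4. The two ends of the formula.

\S 5. The top classes.

\S 6. Arbitrary holonomies and vector bundles.

\vspace{.2in}

{\bf 2. A review of the index formula.}

Let $V$ be the Lie algebra of a maximal torus $T$, identified with its dual by the inner product in which long roots have square length $2$. Let $R\supset R^+$ be the roots and the positive roots, and write $\alpha(\xi)=(\alpha,\xi)$. Let $\Lambda\supset\Lambda^\vee$ be the weight and coroot lattices, and put $\kappa=\#(\Lambda/\Lambda^\vee)$. The dual Coxeter number $h^\vee$ satisfies $\sum_{\alpha>0}\alpha\otimes\alpha=h^\vee\,\mathrm{Id}$. Fix basic invariants $\sigma_1,\dots,\sigma_\ell$ of $W$, of degrees $2=d_1<d_2\leq\dots\leq d_\ell$.

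A {\em flat} is an intersection of root hyperplanes, $V$ included. For a flat $X$, let $R_X$ be the set of roots vanishing on $X$, let $W_X$ be its Weyl group, and let $X^o$ be the part of $X$ where no other root vanishes. Then $W_X$ is the stabilizer of each point of $X^o$. The common fixed space of any subset of $W$ is a flat, and every non-zero flat contains a $W$-conjugate of a fundamental weight.

Let $S$ be a closed Riemann surface of genus $g\geq1$ with $s\geq1$ marked points. For $\gamma_1,\dots,\gamma_s$ in the closed fundamental alcove, let $M_\gamma$ be the moduli space of flat connections on the punctured surface with holonomies conjugate to $\exp(2\pi\gamma_j)$. The closed surface is the case $s=1$, $\gamma_1=0$. Call $\gamma$ {\em generic} if
$$(w_1\gamma_1+\dots+w_s\gamma_s,\varpi)\notin\Z$$
for all $w_j\in W$ and all fundamental weights $\varpi$. This says that no connection in $M_\gamma$ is reducible, that is, has infinite stabilizer. Indeed, a reducible connection reduces to a maximal Levi subgroup $L$, and a product of boundary holonomies in $L$ is a product of $g$ commutators exactly when it lies in $[L,L]$.

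{\em Until the end of Sect.~5, $\gamma$ is generic and each $\gamma_j$ lies in the open alcove.} Then $M=M_\gamma$ is a compact complex orbifold of dimension
$$N=D+(g-1)\ell,\qquad D=(2g-2+s)\,\#R^+ .$$
It is the stable locus in the stack $\mathfrak M$ of holomorphic $G_{\mathbb C}$-bundles with Borel reductions at the marked points ([T, \S9], [BS]). We integrate over $M$ as a stack. A small change of $\gamma$ does not change $M$. So we take $\gamma_2,\dots,\gamma_s$ rational, and let $\gamma_1$ vary in an open set $U$ on which $M$ is constant and $\gamma$ is generic.

Let $\cL$ be the line bundle of level one. Let $\cO_j(\nu)$, $\nu\in\Lambda$, be the line bundles at the $j$-th point, with dominant $\nu$ positive along the flag variety. Define $V$-valued classes $x_j$ by $(\nu,x_j)=c_1(\cO_j(\nu))$. The symplectic class is
$$\omega_\gamma=c_1(\cL)+\sum_j(\gamma_j,x_j).$$
Evaluate $\sigma_r$ on the universal bundle, and slant with $1$-cycles $C$ and with $[S]$. This gives classes $b_{r,C}$ and $f_r$, where $f_1$ is a non-zero multiple of $c_1(\cL)$. The $x_j$, $b_{r,C}$ and $f_r$ generate $H^*(M)$ ([AB], [BTW]; see also [TW1, \S2]).

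Give these generators the {\em depths} $1$, $d_r-1$ and $d_r-2$ respectively, and let $\cF^m$ be the ideal spanned by the monomials of depth at least $m$. Only $f_1$ has depth zero. The ring $A$ is generated by the $x_j$, so $A^m\subset\cF^m$.

We now state the index formula. Fix an integer $k>0$, a number $0\leq q<1$, virtual characters $\chi_r$ of $G$ viewed as functions on $V/2\pi\Lambda^\vee$, and formal variables $\tau_r$. Let
$$P_q(u)=\frac{1-q^2}{1-2q\cos u+q^2},\qquad
B(\theta)=k\theta+\sum_{\alpha>0}\alpha\int_0^{\alpha(\theta)}P_q(u)\,du+\sum_r\tau_r\nabla\chi_r(\theta).$$
At $\tau=0$ the derivative $B'$ is symmetric and at least $k$, so $B$ is a diffeomorphism of $V$. It commutes with $W$, and $B(\theta+2\pi d)=B(\theta)+2\pi(k+h^\vee)d$ for $d\in\Lambda^\vee$. Let $\theta_\lambda$ be the solution of $B(\theta)=2\pi\lambda$, a formal series in $\tau$. It is regular in $T$ exactly when $\alpha(\lambda)\notin(k+h^\vee)\Z$ for every root. Let $\Lambda_k$ be the set of these $\lambda\in\Lambda$.

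Write $E_C\chi$ and $E_S\chi$ for the $K$-theory classes obtained by slanting the universal bundle of $\chi$ with $C$ and with $[S]$. Let $\Psi$ be a product of classes $E_C\chi$. Let $\mathcal P$ be a linear combination of products of bundles $\cO_j(\nu)$, viewed also as a function on $T^s$. Put
$$\mathcal E=\cL^k\otimes\bigotimes_j\cO_j(\nu_j)\otimes\mathcal P\otimes\Psi\otimes\exp\Big(\sum_r\tau_rE_S\chi_r\Big).$$
The theorem of Teleman and Woodward ([TW, \S6], [TW1, \S3]), combined as in those papers with the Weyl character formula at each marked point, says that
\begin{multline}
\sum_{a\geq0}(-q)^a\,\mathrm{Ind}(\mathfrak M;\Omega^a\otimes\mathcal E)
=\sum_{\lambda\in\Lambda_k/(k+h^\vee)\Lambda^\vee}
\Big[\kappa(1-q)^\ell\det B'\prod_{\alpha\in R}\frac{1-qe^{i\alpha(\theta)}}{1-e^{i\alpha(\theta)}}\Big]^{g-1}[\Psi]\\
\times\sum_w\mathcal P(w_1\theta,\dots,w_s\theta)\prod_{j=1}^s\Big(e^{i(\nu_j,w_j\theta)}\prod_{\alpha>0}\frac{1-qe^{-i\alpha(w_j\theta)}}{1-e^{-i\alpha(w_j\theta)}}\Big)
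\end{multline}
as series in $q$ and $\tau$, with $\theta=\theta_\lambda$. Here and below, $w$ runs over the tuples in $W^s$ with $w_1=1$. The factor $[\Psi]$ is the signed sum, over all ways of pairing off the factors of $\Psi$, of the products of the contractions $\#(C\cap C')\,(\nabla\chi,(B')^{-1}\nabla\chi')$.

We also need that, for $\nu_j=k\gamma_j$ and $k$ large, each coefficient in $\tau$ of the left side of (1) equals the corresponding index over $M$, for all $a$ at once ([TW1, \S2], based on [T, \S7]). The proof given there is uniform for $\gamma_1$ in a compact subset of $U$, as we now recall. An unstable stratum has a destabilizing vector $\beta$, the projection to a non-zero flat of some $d+\sum w_j\gamma_j$ with $d\in\Lambda^\vee$. The stratum contributes nothing, for any $a$, once all $\beta$-weights of $\mathcal E$ have the same sign as the weight of the polarization $\cL^k\otimes\bigotimes\cO_j(k\gamma_j)$. That weight has size $k|\beta|^2$, the other factors have weights $O(|\beta|)$, and genericity gives a uniform lower bound for $|\beta|$.

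For such $k$ the left side of (1) is a polynomial in $q$, and the right side is analytic on $[0,1)$. So (1) holds for all $0\leq q<1$, with $M$ in place of $\mathfrak M$.

\vspace{.2in}

{\bf 3. Intersection numbers with the Chern class.}

Write $c_t(M)=\sum t^ic_i(M)$. Let $\delta_2,\dots,\delta_\ell$ be formal variables, and put
$$Q(\xi)=\tfrac12|\xi|^2+\sum_{r\geq2}\delta_r\sigma_r(i\xi).$$
For $t\geq0$ and $\lambda\in\Lambda$, consider the equation
\begin{equation}
\nabla Q(\xi)+2\sum_{\alpha>0}\alpha\,\arctan(t\alpha(\xi))=2\pi\lambda .
\end{equation}
The derivative of its left side is
$$H=\Hess Q+\sum_{\alpha>0}\frac{2t}{1+t^2\alpha(\xi)^2}\,\alpha\otimes\alpha ,$$
and $H\geq1$ at $\delta=0$. So (2) has a unique solution $\xi_\lambda$, a formal series in $\delta$. By Weyl symmetry, its constant term lies in the same open chamber as $\lambda$ when $\lambda$ is regular.

Let $p$ be a polynomial on $V^s$ and $\psi$ a monomial in the $b_{r,C}$. Define $[\psi]$ like $[\Psi]$, with $\sigma_r(i\xi)$ and $H$ in place of $\chi$ and $B'$. The signs of the $f_r$ and of the contractions depend on orientation conventions, and play no role below.

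\vspace{.1in}

{\bf Theorem 1:} {\em For every $t\geq0$, as distributions in $\gamma_1\in U$ and coefficient by coefficient in $\delta$,}
\begin{multline}
\int_Mc_t(M)\,p(x)\,\psi\,e^{\omega_\gamma+\sum\delta_rf_r}
=\kappa^{g-1}\sum_{\lambda\in\Lambda\cap V^o}\Big[\det H\prod_{\alpha\in R}\Big(t+\frac1{i\alpha(\xi)}\Big)\Big]^{g-1}[\psi]\\
\times\sum_wp(iw_1\xi,\dots,iw_s\xi)\prod_{j=1}^s\Big(e^{i(\gamma_j,w_j\xi)}\prod_{\alpha>0}\Big(t+\frac1{i\alpha(w_j\xi)}\Big)\Big),
\end{multline}
{\em where $\xi=\xi_\lambda$.}

\vspace{.1in}

{\em Proof.} First fix $t>0$. Choose $\chi_r$, with real coefficients, so that $\chi_r(\theta)=\sigma_r(i\theta)+O(|\theta|^{d_r+1})$. In (1) take
$$q=1-\frac1{kt},\qquad\nu_j=k\gamma_j,\qquad\tau_r=k^{d_r-1}\delta_r\quad(r\geq2),$$
where $k$ runs through large multiples of the denominators of $\gamma_2,\dots,\gamma_s$. Obtain $\mathcal P$ from $p$ by replacing each $(\nu,x_j)$, for $\nu$ in a basis of $\Lambda$, with $k(\cO_j(\nu)-1)$. Obtain $\Psi$ from $\psi$ by replacing $b_{r,C}$ with $k^{d_r-1/2}E_C\chi_r$. Let $\varphi\in C_c^\infty(U)$. Multiply (1) by $\mathrm{vol}(V/\Lambda)\,k^{-\ell}\varphi(\nu_1/k)$, sum over $\nu_1\in\Lambda$, and let $k\to\infty$.

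On the left we use Kawasaki's index formula [Ka]. A twisted sector contributes $z^{\nu_1}$ times a polynomial in $\nu_1$ whose coefficients grow polynomially in $k$. Here $z\in T$ is the action of the automorphism on the Borel reduction at the first point. We have $z\neq1$, because an automorphism of finite order that is unipotent on one fibre is trivial. By Poisson summation, these sectors contribute $O(k^{-\infty})$ to the average.

In the untwisted sector, divide each class of degree $a$ by $k^a$ and multiply the integral by $k^N$. Then $\mathrm{ch}\,\mathcal E$ tends to $p(x)\psi e^{\omega_\gamma+\sum\delta_rf_r}$. Each Chern root $y$ of $M$ contributes
$$k\cdot\frac yk\cdot\frac{1-qe^{-y/k}}{1-e^{-y/k}}\longrightarrow\frac1t+y .$$
So the average tends to $t^{-N}$ times the left side of (3), integrated against $\varphi$.

On the right, put $\xi=k\theta$ and $\hat\varphi(\xi)=\int\varphi(\gamma_1)e^{i(\gamma_1,\xi)}d\gamma_1$. Poisson summation replaces $e^{i(\nu_1,\theta)}$ by $\sum_{d\in\Lambda^\vee}\hat\varphi(k(\theta+2\pi d))$. The other factors are periodic, so we obtain a sum over all of $\Lambda_k$ with the factor $\hat\varphi(\xi)$. Locally uniformly, and with all derivatives,
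$$\frac{P_q(u/k)}k\to\frac{2t}{1+t^2u^2},\qquad k^{d_r}\chi_r(\xi/k)\to\sigma_r(i\xi),\qquad
\frac{1-qe^{-iu/k}}{1-e^{-iu/k}}\to1+\frac1{itu}\quad(u\neq0).$$
Hence $k\theta_\lambda\to\xi_\lambda$, $B'/k\to H$ and $(1-q)^\ell\det B'\to t^{-\ell}\det H$. Since $N=D+(g-1)\ell$, each term tends to $t^{-N}$ times the corresponding term of (3), integrated against $\varphi$.

It remains to dominate the sum. We have $0<P_q/k\leq2t$, so at $\delta=0$ the map $\xi\mapsto B(\xi/k)$ is bi-Lipschitz, uniformly in $k$. Thus $|\xi|$ is comparable with $|\lambda|$. The map also carries affine walls to affine walls, and $\Lambda_k$ keeps a fixed distance from its walls. So $k|1-e^{i\alpha(\xi)/k}|$ is bounded below at the solutions. Therefore $P_q(\alpha(\xi)/k)/k$, the quotients in (1), and all their $\xi$-derivatives are bounded there. The functions $k^{d_r}\chi_r(\xi/k)$ and $\mathcal P$, and their derivatives, grow at most polynomially in $\xi$, uniformly in $k$. Each coefficient in $\delta$ of a term is a polynomial in these quantities and the bounded matrix $(B'/k)^{-1}$, multiplied by derivatives of $\hat\varphi(\xi)$. It thus decays rapidly in $\lambda$, uniformly in $k$. This proves (3) for $t>0$.

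For the terms of (3), the same bounds hold uniformly in $0<t\leq1$. Letting $t\to0$ gives the case $t=0$. $\Box$

{\bf Remark 1.} At $t=0$, (3) is Witten's formula [W], [Me]. If also $\delta=0$ and $\psi=1$, then $\xi_\lambda=2\pi\lambda$, and the Weyl character formula turns (3) into Formula (2) of [Liu], up to normalization. For $SU(n)$, an iterated residue for the left side of (3) with central holonomy is given in [EK, \S5]. The advantage of (3) is that it is an identity for real $t$, so we may let $t\to\infty$. $\Box$

\vspace{.2in}

{\bf 4. The two ends of the formula.}

Put $a=\sum_jw_j^{-1}\gamma_j$, so that the exponentials in (3) combine to $e^{i(a,\xi)}$. By genericity, $a$ lies in the open set
$$V_{\rm gen}=\{a\in V:\ (a,v)\notin\Z\ \mbox{for all $W$-conjugates $v$ of fundamental weights}\}.$$
By a {\em fraction} on a flat $X$ we mean a homogeneous polynomial on $X$ divided by a product of roots not in $R_X$. On $X=0$, a fraction of positive degree is zero. The next lemma uses a standard partial fraction argument from the theory of Bernoulli series [Sz], [BV].

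\vspace{.1in}

{\bf Lemma 1:} {\em As distributions in $a\in V_{\rm gen}$:

(i) $\sum_{\mu\in\Lambda\cap X}e^{2\pi i(\mu,a)}=0$ for every flat $X\neq0$;

(ii) $\sum_{\mu\in\Lambda\cap X^o}K(\mu)e^{2\pi i(\mu,a)}=0$ for every fraction $K$ of positive degree on a flat $X$.}

\vspace{.1in}

{\em Proof.} The sum in (i) is killed by $1-e^{2\pi i(v,a)}$, where $v\in X$ is a conjugate of a fundamental weight. This factor does not vanish on $V_{\rm gen}$.

For (ii) we use induction on $\dim X$, the case $X=0$ being trivial. If the roots in the denominator of $K$ span $X^*$, then the numerator, which has positive degree, lies in the ideal that they generate. So $K$ is a sum of fractions of the same degree with shorter denominators. We may therefore assume that the roots in the denominator all vanish on some $v\in X$ conjugate to a fundamental weight.

Remove from $X$ only the hyperplanes $\alpha=0$ with $\alpha\notin R_X$ and $\alpha(v)=0$, and call the rest $X'$. It is invariant under translation by $v$, and $K$ is polynomial along $v$. So the sum over $\Lambda\cap X'$ is killed by a power of $1-e^{2\pi i(v,a)}$, and vanishes on $V_{\rm gen}$. Finally $X'\setminus X^o$ is a disjoint union of sets $Y^o$ for smaller flats $Y$, and the sums over these vanish by induction. $\Box$

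\vspace{.1in}

The second lemma is known from the theory of Calogero systems [CS]. We include a short proof. Let $\mathcal D$ be a component of the complement in $V$ of the hyperplanes of $R_X$, and put $R_X^+=R_X\cap R^+$.

\vspace{.1in}

{\bf Lemma 2:} {\em The map $\Gamma(\zeta)=\zeta-2\sum_{\alpha\in R_X^+}\alpha/\alpha(\zeta)$ has a unique zero $\zeta_0$ in $\mathcal D$, and $\det\Gamma'(\zeta_0)=\#W_X$.}

\vspace{.1in}

{\em Proof.} $\Gamma$ is the gradient of the strictly convex proper function $\frac12|\zeta|^2-2\sum\log|\alpha(\zeta)|$ on $\mathcal D$, which gives the first claim. Let $\pi_1,\dots,\pi_\ell$ be basic invariants of $W_X$ on $V$, of degrees $e_1,\dots,e_\ell$. Then
$$(\Gamma,\nabla\pi_n)=e_n\pi_n-\tilde\pi_n,\qquad\tilde\pi_n=2\sum_{\alpha\in R_X^+}\frac{\alpha(\nabla\pi_n)}{\alpha(\zeta)} .$$
Here $\tilde\pi_n$ is an invariant polynomial of degree $e_n-2$, hence a polynomial in the basic invariants of degree less than $e_n$. Taking gradients at $\zeta_0$ gives $\Gamma'\nabla\pi_n=e_n\nabla\pi_n-\nabla\tilde\pi_n$. The vectors $\nabla\pi_n(\zeta_0)$ form a basis, because $\zeta_0$ is regular for $W_X$. In this basis $\Gamma'$ is triangular, with determinant $\prod e_n=\#W_X$. $\Box$

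\vspace{.1in}

For a multi-index $I=(I_2,\dots,I_\ell)$ put $\|I\|=\sum I_r(d_r-2)$. Let $Z=p(x)\,\psi\prod_{r\geq2}f_r^{I_r}$ be a monomial of depth $m$. The polynomial
$$J_Z(t,\gamma_1)=\int_Mc_t(M)\,Z\,e^{\omega_\gamma}$$
is $I!$ times the coefficient of $\delta^I$ in (3).

\vspace{.1in}

{\em The end $t=0$.} Here the coefficient of $\delta^I$ in $\xi_\lambda$ is a homogeneous polynomial in $\lambda$ of degree $1+\|I\|$. In (3) there are $D$ roots in the denominator, and each $b_{r,C}$ in $\psi$ contributes a gradient of degree $d_r-1$. So the term of $J_Z$ indexed by $(\lambda,w)$ is $e^{2\pi i(\lambda,a)}$ times a sum of fractions of degree at least $m-D$, with coefficients polynomial in $a$. Lemma 1(ii) gives
\begin{equation}
J_Z(0,\gamma_1)=0\qquad\mbox{if }m>D .
\end{equation}

Now take for $p$ the polynomial of degree $D$
$$\eta=\Big(\prod_{\alpha\in R}\alpha(x_1)\Big)^{g-1}\prod_{j=1}^s\prod_{\alpha>0}\alpha(x_j),$$
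with $\psi=1$ and $\delta=0$. It cancels the denominators in (3) and leaves $\kappa^{g-1}\sum_w\sum_{\lambda\in\Lambda\cap V^o}e^{2\pi i(\lambda,a)}$. The sum of $\det w'$ over the stabilizer of $\lambda$ is $1$ if $\lambda$ is regular, and $0$ otherwise. Insert this, and sum first over the $\lambda$ fixed by a given $w'$. By Lemma 1(i), only the $w'$ with no non-zero fixed vector survive. There are $E_1$ of them, each of determinant $(-1)^\ell$. Hence
\begin{equation}
\int_M\eta\,e^{\omega_\gamma}=(-1)^\ell\kappa^{g-1}(\#W)^{s-1}E_1 .
\end{equation}
A Coxeter element has no non-zero fixed vector, so $E_g\geq E_1>0$.

\vspace{.1in}

{\em The end $t=\infty$.} Put $\eps=t^{-1/2}$. Let $\lambda$ lie in the open chamber $\mathcal C$, let $\rho_{\mathcal C}$ be half the sum of the roots positive on $\mathcal C$, and put $\mu=\lambda-\rho_{\mathcal C}$. Then $\mu$ lies in the closure of $\mathcal C$. Let $X$ be the flat with $\mu\in X^o$, and let $\mathcal D$ be the chamber of $R_X$ containing $\mathcal C$. This is a bijection between the regular $\lambda$ and the triples $(X,\mathcal D,\mu)$ with $\mu\in\Lambda\cap X^o$. For each $X$ there are $\#W_X$ choices of $\mathcal D$.

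Fix $X$ and $\mathcal D$. Since $\arctan(tu)=\frac\pi2\,\mathrm{sgn}(u)-\arctan(\eps^2/u)$, equation (2) on $\mathcal C$ reads
$$\nabla Q(\xi)-2\sum_{\alpha>0}\alpha\,\arctan(\eps^2/\alpha(\xi))=2\pi\mu .$$
Let $y$ be the formal solution of $\nabla Q(y)=2\pi\mu$. By Weyl invariance it lies in the complexification of $X$. Put $\xi=y+\eps\zeta$ and $u_\alpha=\eps/\alpha(\xi)$. With $v_\alpha=\eps/\alpha(2\pi\mu)$ for $\alpha\notin R_X$, we have
$$u_\alpha=\frac1{\alpha(\zeta)}\quad(\alpha\in R_X),\qquad
u_\alpha=\frac{v_\alpha}{\alpha(y)/\alpha(2\pi\mu)+v_\alpha\alpha(\zeta)}\quad(\alpha\notin R_X),$$
and the equation becomes
\begin{equation}
\frac{\nabla Q(y+\eps\zeta)-\nabla Q(y)}\eps-2\sum_{\alpha>0}\alpha\,\frac{\arctan(\eps u_\alpha)}\eps=0 .
\end{equation}
The derivative of the left side in $\zeta$ is
$$H=\Hess Q(\xi)+2\sum_{\alpha>0}\frac{u_\alpha^2}{1+\eps^2u_\alpha^2}\,\alpha\otimes\alpha .$$

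At $\delta=0$, equation (6) depends on $\mu$ only through $v=(v_\alpha)$. It is analytic in $(\zeta,\eps,v)$, and at $\eps=v=0$ it is $\Gamma(\zeta)=0$. By Lemma 2 and the implicit function theorem, it has an analytic solution $\zeta(\eps,v)$ with $\zeta(0,0)=\zeta_0$. The numbers $|\alpha(\mu)|$, $\alpha\notin R_X$, are bounded below on $\Lambda\cap X^o$, so $v=O(\eps)$ uniformly in $\mu$. Hence there is one range of small $\eps$ in which, for every $\mu$, the point $2\pi\mu+\eps\zeta(\eps,v)$ lies in $\mathcal C$. It is then $\xi_\lambda$.

To keep track of homogeneity, say that a function of $(\mu,\eps)$ has {\em order $\geq e$} if it is a finite sum of terms
$$K(\mu)\,\eps^b\,h(\eps,v),\qquad b\geq0,\quad\deg K+b\geq e ,$$
where $K$ is a fraction on $X$, and $h$ is analytic near $0$ and may depend smoothly on $\gamma_1$. A series in $\delta$ has order $\geq e$ if its coefficient of $\delta^I$ has order $\geq e+\|I\|$ for every $I$. Orders add under products.

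The series $y$ has order $\geq1$, and $\alpha(y)/\alpha(2\pi\mu)$ has order $\geq0$ and constant term $1$. The first term of (6) is $\zeta+\sum\delta_rL_r$, where $L_r$ is a polynomial in $(y,\eps,\zeta)$, homogeneous of degree $d_r-2$ in $(y,\eps)$. For $I\neq0$, the coefficient of $\delta^I$ in (6) expresses $H|_{\delta=0}\,\zeta_I$ in terms of earlier coefficients of $\zeta$. The inverse of $H|_{\delta=0}$ is analytic in $(\eps,v)$. By induction on $I$, the series $\zeta$ has order $\geq0$.

It follows that $u_\alpha$, $H$, $H^{-1}$ and $e^{i(a,\xi-2\pi\mu)}$ have order $\geq0$, and that $\xi$ has order $\geq1$. Also
$$t+\frac1{i\alpha(\xi)}=t\,(1-i\eps u_\alpha).$$
So the term of $J_Z$ indexed by $(\lambda,w)$ is
$$\kappa^{g-1}\,t^D\,e^{2\pi i(\mu,a)}\,\Phi(\mu,\eps),\qquad\mbox{where $\Phi$ has order }\geq m .$$

Substitute $v_\alpha=\eps/\alpha(2\pi\mu)$ and apply Taylor's theorem in $\eps$. Each $v_\alpha$ has total degree zero in $(\mu,\eps)$, so for some $n$
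$$\Phi=\sum_{b<m}\eps^bK_b(\mu)+O\big(\eps^m(1+|\mu|)^n\big),$$
where $K_b$ is a sum of fractions of degree at least $m-b>0$, with coefficients smooth in $\gamma_1$. The same estimate holds for the $\gamma_1$-derivatives of the remainder.

Integrate against $\varphi\in C_c^\infty(U)$ and sum over $\mu$. The $K_b$ contribute nothing, by Lemma 1(ii). Integration by parts in $\gamma_1$ makes the remainder decay rapidly in $\mu$, so it contributes $O(\eps^m)$. Thus $\int\varphi\,J_Z\,d\gamma_1=O(t^{D-m/2})$ for every $\varphi$. Since $J_Z$ is a polynomial,
\begin{equation}
\deg_tJ_Z\leq D-\frac m2 .
\end{equation}

For $Z=1$, Lemma 2 gives $\Phi=(\#W_X)^{g-1}+O(\eps)$. Summing over $\mathcal D$ as well, the coefficient of $t^D$ in $J_1$ is
$$\kappa^{g-1}\sum_w\sum_X(\#W_X)^g\sum_{\mu\in\Lambda\cap X^o}e^{2\pi i(\mu,a)} .$$
In the two inner sums, each $\mu\in\Lambda$ is counted once for each $g$-tuple in $W$ that fixes it. Sum first over the $\mu$ fixed by a given tuple. By Lemma 1(i), the tuple contributes $1$ if its fixed space is zero, and $0$ otherwise. Therefore
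\begin{equation}
\int_Mc_D(M)\,e^{\omega_\gamma}=\kappa^{g-1}(\#W)^{s-1}E_g .
\end{equation}

\vspace{.2in}

{\bf 5. The top classes.}

Modulo the $x_j$, the class $f_1$ is a multiple of $\omega_\gamma$. So $\cF^m$ is spanned by products $\omega_\gamma^bZ$, where $Z$ is a monomial of depth at least $m$ not involving $f_1$. For given $i$ and $Z$, only one power of $\omega_\gamma$ contributes to $\int c_iZe^{\omega_\gamma}$.

Hence (4) says that integration vanishes on $\cF^{D+1}$, and (7) says that it vanishes on $c_i\cF^m$ for $m>2(D-i)$. These are ideals, so by Poincar\'e duality they are zero.

In particular, $\cF^1$ annihilates both $A^D$ and $c_D$. The ring $H^*(M)/\cF^1$ is generated by $\omega_\gamma$. So a class of degree $D$ annihilated by $\cF^1$ is determined by its pairing with $\omega_\gamma^{(g-1)\ell}$. Comparing (5) and (8), we have proved:

\vspace{.1in}

{\bf Theorem 2:} {\em Let $\gamma$ be generic, with each $\gamma_j$ in the open alcove. Then $\cF^{D+1}=0$, and $c_i(M)\,\cF^m=0$ for $m>2(D-i)$. The space $A^D$ is one-dimensional and spanned by $\eta$, and}
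$$c_D(M)=(-1)^\ell\,\frac{E_g}{E_1}\,\eta\neq0 .$$

\vspace{.1in}

{\bf Remark 2.} Lim, Moreira and Pi [LMP] give $\sigma_r$ and its slant products the {\em Chern degree} $d_r$. They ask for the top Chern degree for $G$-bundles, that is, the least Chern degree of a monomial with non-zero integral. Give the $x_j$ Chern degree $1$. A monomial of degree $N$ and depth $m$ then has Chern degree $2N-m$. By Theorem 2 and (5), the answer for our spaces is $N+(g-1)\ell$. This is the same expression that [LMP] obtain from [EK] for vector bundles. $\Box$

\vspace{.2in}

{\bf 6. Arbitrary holonomies and vector bundles.}

Now let the $\gamma_j$ be arbitrary points of the closed alcove. Let $M\subset M_\gamma$ be the orbifold of irreducible connections, and $D=\dim_{\mathbb C}M-(g-1)\ell$. Let $G_j$ be the centralizer of $\exp(2\pi\gamma_j)$, and $W_j$ its Weyl group. As in [Liu, \S5], we compare $M$ with a nearby space. Choose a generic $\gamma'$ close to $\gamma$, with each $\gamma'_j$ in the open alcove. We write $D'$ and $\eta'$ for the objects of Theorem 2 on $M_{\gamma'}$.

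The stack of bundles with Borel structures fibres over the stack with the parahoric structures defined by $\gamma$, and $\gamma$-stable objects lift to $\gamma'$-stable ones ([T, \S9], [TW1, \S2], [BS]). This gives an open subset $M'\subset M_{\gamma'}$ and a holomorphic bundle
$$\pi:M'\longrightarrow M\qquad\mbox{with fibre }\prod_jG_j/T .$$
If $\gamma$ is generic, then $M=M_\gamma$ and $M'=M_{\gamma'}$. The vertical tangent bundle $T_\pi$ has rank $D'-D$. Its Chern roots are the $\alpha(x_j)$ for $\alpha$ in
$$R_j^+=\{\alpha\in R:\ \alpha(\gamma_j)\in\Z,\ \alpha(\gamma'_j)>\alpha(\gamma_j)\}.$$
Let $e$ be their product. Then $\pi_*e=\chi$, where $\chi=\prod\#W_j$. In particular $\pi^*$ is injective.

The ring $A$ consists of the characteristic classes of the $G_j$-bundles at the boundary. These are the classes on $M$ that pull back to polynomials in the $x_j$ invariant under $\prod W_j$. By Riemann--Roch, the even part of $\mathrm{ch}(TM)$ is such a class, so $A$ contains the Pontryagin ring. The quotient of polynomials $\eta'/e$ is an invariant polynomial, and we define $\eta\in A^D$ by $\pi^*\eta=\eta'/e$.

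Since $c(M')=\pi^*c(M)\,c(T_\pi)$, for any class $u$ on $M$ we have
$$\pi_*(e\,\pi^*u)=\chi\,u,\qquad\pi_*\big(c_{i+D'-D}(M')\,\pi^*u\big)=\chi\,c_i(M)\,u .$$
Let $u\in A^m$, and restrict Theorem 2 to $M'$. If $m>D$, then $e\,\pi^*u=0$, so $u=0$. If $m=D$, then $e\,\pi^*u$ is a multiple of $\eta'$, so $u$ is a multiple of $\eta$. If $m>2(D-i)$, the second formula gives $c_i(M)u=0$. With $i=D$ and $u=1$, it gives the formula for $c_D$.

Finally let $\gamma$ be generic. Then $\omega_{\gamma'}-\pi^*\omega_\gamma$ lies in $\cF^1$, which annihilates $\eta'$ and $c_{D'}(M')$. So (5) and (8) hold on $M$ after division by $\chi$. Altogether:

\vspace{.1in}

{\bf Theorem 3:} {\em Let $G$ be compact, simple and simply connected, let $g\geq1$, and let the boundary holonomies be arbitrary. On the moduli space $M$ of irreducible flat connections:

(A) $c_i(M)\cdot A^m=0$ for $m>\min(D,\,2D-2i)$.

(B) $A^D=\R\,\eta$, and $c_D(M)=(-1)^\ell(E_g/E_1)\,\eta$.

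(C) If there are no reducible connections, then $\eta$ and $c_D(M)$ are non-zero, and}
$$\int_Mc_D(M)\,e^{\omega_\gamma}=\frac{\kappa^{g-1}(\#W)^{s-1}}{\prod_j\#W_j}\,E_g .$$

\vspace{.1in}

Take $G=SU(n)$, $s=1$, and $\gamma_1$ the $d$-th fundamental weight, with $d$ prime to $n$. This $\gamma$ is generic. Up to a gerbe for the centre, $M$ is the space $\mathcal N(n,d)$ of stable bundles of rank $n$ with fixed determinant of degree $d$, and $D=n(n-1)(g-1)$. Let $X_1,\dots,X_n$ be the Chern roots of a universal bundle at a point of $S$, and put
$$\eta_0=\prod_{a<b}(X_a-X_b)^{2g-2}.$$
The set $R_1^+$ contains $d(n-d)$ negative roots, and $d(n-d)\equiv n-1\pmod2$. Hence $\eta=(-1)^{n-1}(-1)^{D/2}\eta_0$.

A tuple in $S_n$ has no common non-zero fixed vector in $V$ exactly when it generates a transitive subgroup. Such a tuple is a transitive action of the free group $F_g$ on $\{1,\dots,n\}$, and each subgroup of index $n$ is the stabilizer of $1$ in exactly $(n-1)!$ of these actions. Since $E_1=(n-1)!$, we obtain the second conjecture of Earl and Kirwan, with its constant.

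\vspace{.1in}

{\bf Corollary 1:} {\em For coprime $n$ and $d$,
$$c_{n(n-1)(g-1)}\big(\mathcal N(n,d)\big)=(-1)^{n(n-1)(g-1)/2}\,a_n(F_g)\,\eta_0\neq0 ,$$
where $a_n(F_g)$ is the number of subgroups of index $n$ in the free group on $g$ generators.}

\vspace{.1in}

For $n=2$ we have $a_2(F_g)=2^g-1$, which recovers the formula $c_{2g-2}=(-1)^{g-1}(2^g-1)\eta_0$ of [Z] and [EK]. For $n=3$ the constant is $a_3(F_g)=3\cdot6^{g-1}-3\cdot2^{g-1}+1$.

{\bf Remark 3.} If $G$ is a product of simple groups, then $M$ is a product, and Theorem 3 follows from the K\"unneth formula. If $G$ is semi-simple but not simply connected, each component of $M$ is a finite quotient of a moduli space for the universal cover. So the vanishing and non-vanishing statements hold for every compact connected semi-simple group. $\Box$

{\bf Remark 4.} Assume that there are no reducible connections. By (C), the bound in (A) is attained at $i=0$ and at $i=D$. It is also attained for $i\leq(g-1)\ell$. Indeed, Riemann--Roch gives $\pi^*c(M)\equiv\exp(2h^\vee\pi^*\omega_\gamma)$ modulo $\cF^1$. Hence $c_i\eta=(2h^\vee\omega_\gamma)^i\eta/i!$, which is non-zero in this range by (5).

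For $(g-1)\ell<i<D$ we have not proved that the bound is attained, nor that $c_i(M)\neq0$. Also, our sharpness statement concerns the ring $A$, which can be larger than the ring generated by the Pontryagin classes of $TM$. $\Box$

\end{document}
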